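# The blow-up formula for Gromov–Witten theory in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tilde X$ be the blow-up of a smooth projective variety $X$ along a smooth centre $Z$ of codimension $r$. We prove that the Gromov–Witten cohomological field theory of $\tilde X$ is a Givental transform of the theories of $X$ and of $r-1$ copies of $Z$. The transform is determined in genus zero, and no positivity or semisimplicity is assumed. It follows that the Virasoro conjecture is a birational invariant in dimension at most three, and that it holds for all rational threefolds.

## 1. Introduction

Let $X$ be a smooth connected complex projective variety. Let $Z\subset X$ be a smooth connected subvariety of codimension $r\ge2$ with normal bundle $N$. Let $\tilde X$ be the blow-up, with exceptional divisor $j:D\to\tilde X$ and projection $\pi:D\to Z$.

### Previous results

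In genus zero, Iritani [I] decomposed the quantum $D$-module of $\tilde X$ into those of $X$ and $r-1$ copies of $Z$. Iritani and Koto [IK] did the same for projective bundles.

In higher genus, the invariants of $\tilde X$ are determined by those of $X$ and $Z$ through a recursive algorithm [MP, HLR, F]. Formulas are known for special invariants under positivity hypotheses; see Lee–Yun [LY]. When quantum cohomology is semisimple, Teleman's theorem [T] lifts Iritani's decomposition to all genera. To my knowledge no general all-genus formula was known.

Write $\mathrm{Vir}(Y)$ for the Virasoro conjecture for $Y$, in all genera and with all insertions [Ge]. The strongest transfer results I know are these.

- Coates, Givental and Tseng [CGT] proved that Vir holds for a split toric bundle if and only if it holds for the base.
- OpenAI [O1] proved $\mathrm{Vir}(B)\Rightarrow\mathrm{Vir}(\mathbb P(E))$ for every vector bundle $E\to B$.
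- OpenAI [O2] proved Vir for complete intersections in projective space, and on the way for certain blow-ups of them.
- Guo, Wu and You [GWY] passed Vir from the components and double locus of a suitable degeneration to its general fibre.

### New results

The main result is Theorem 1, stated in §2.3. It is an identity of cohomology classes on $\overline{\mathcal M}_{g,n}$, for arbitrary $X$, $Z$ and $g$. It has the following consequences.

**Theorem 2.** *If $\mathrm{Vir}(X)$ and $\mathrm{Vir}(Z)$ hold, then so does $\mathrm{Vir}(\tilde X)$. Conversely, $\mathrm{Vir}(\tilde X)$ implies $\mathrm{Vir}(X)$, and it implies $\mathrm{Vir}(Z)$ with the curve classes of $Z$ taken modulo torsion.*

**Corollary 3.**

1. *Vir is a birational invariant of smooth projective varieties of dimension at most three. In particular it holds for every smooth projective rational threefold.*
2. *With curve classes taken modulo torsion, the Virasoro conjecture for all smooth projective varieties is equivalent to its special case for blow-ups of projective spaces along one smooth centre.*

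Section 8 proves the analogous formula for projective bundles, and with it the converse of [O1].

### Method

We follow the strategy of Ontani and Thomas [OT], which builds on Lerman, Edidin–Graham and Jeffrey–Kogan. An algebraic cut turns a GIT quotient into a fixed component of a proper space. One applies virtual localisation there and uses the fact that the total has no pole in the equivariant parameter $\lambda$.

Our cut is $W=\mathrm{Bl}_{Z\times0}(X\times\mathbb P^1)$, which Iritani also uses. Its fixed components are $Z$ and the two quotients $\tilde X$ and $X$. Ontani and Thomas exploit the absence of poles by taking residues. We use it to bound the field of definition of the theory of $W$. Galois conjugation over that field then produces the theories of $X$ and $Z$ inside the theory of $\tilde X$.

The localisation in §4 adapts [CGT]. Moving between branches by monodromy appears in [O1], where it transports Virasoro equations on $\mathbb P(E\oplus\mathcal O)$.

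## 2. The formula

Write $H(Y)=H^*(Y,\mathbb C)$. Odd classes are included, with Koszul signs, but all parameters are even. *Degree* means half the cohomological degree.

### 2.1 Two operations

A *CohFT* on a finite projective module $V$ with perfect pairing $\eta$ is a family of $H^*(\overline{\mathcal M}_{g,n})$-valued multilinear forms $\Omega_{g,n}$ satisfying the symmetry and gluing axioms. We take $n\ge1$ and require no unit. (In Gromov–Witten theory the dilaton equation recovers $n=0$.)

For $\Psi(z):V[[z]]\to V'[[z]]$, let $\Psi^\dagger(z)$ be the adjoint of $\Psi(-z)$. Call $\Psi$ *unitary* if $\Psi^\dagger=\Psi^{-1}$. A unitary $\Psi$ and a CohFT $\Omega'$ on $V'$ give a CohFT on $V$ by a sum over stable graphs:
$$(\Psi^\sharp\Omega')_{g,n}(a_1,\dots,a_n)=\sum_\Gamma\frac1{|\mathrm{Aut}\,\Gamma|}\,\mathrm{gl}_{\Gamma*}\prod_{\text{vertices}}\Omega' .$$
Here the $k$-th leg carries $\Psi(\psi_k)a_k$, and each edge carries
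$$\frac{\eta'^{-1}-(\Psi(\psi)\otimes\Psi(\psi'))\,\eta^{-1}}{\psi+\psi'}.$$
This is Givental's action of the $R$-matrix $\Psi^{-1}$.

For $T\in zV[[z]]$, the *translation* of $\Omega$ is
$$(\mathsf T_T\Omega)_{g,n}(\dots)=\sum_m\frac1{m!}\,\mathrm{forget}_*\,\Omega_{g,n+m}(\dots,T(\psi),\dots,T(\psi)),$$
whenever this converges. By [PPZ, §2],
$$(\Phi\Psi)^\sharp=\Psi^\sharp\Phi^\sharp,\qquad \mathsf T_T\mathsf T_{T'}=\mathsf T_{T+T'},\qquad \mathsf T_T\Psi^\sharp=\Psi^\sharp\mathsf T_{\Psi T}.\tag{1}$$
There $T=O(z^2)$, which ensures convergence. The proofs need only $T(0)=0$, through the following fact.

$(*)$ A rational component with $k\ge1$ insertions of $T$ and at most two other special points contributes zero, since its moduli space has dimension less than $k$.

### 2.2 Gromov–Witten theories

Let $R$ be a $\mathbb C$-algebra with specified commuting derivations. Put $\Lambda=R[[Q,t]]$, where $Q^d$ runs over the effective classes $d\in H_2(X,\mathbb Z)$ and $t$ is a finite set of variables. A superscript $\circ$ means setting $Q=t=0$. The *admissible* derivations are the specified derivations of $R$, the $\omega Q\partial_Q$ for $\omega\in H^2(X)$, and the $\partial/\partial t^\alpha$.

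Let $Y$ be $X$, $Z$ or $\tilde X$, and write $\beta_X$ for the image in $X$ of a curve class $\beta$. Choose:

- a character $\chi:H_2(Y,\mathbb Z)\to R^\times$;
- a class $\tau\in H^{\rm ev}(Y)\otimes\Lambda$ such that $\tau^\circ$ has no $H^2$-component;
- a vector $v\in H^{\rm ev}(Y)\otimes\Lambda[[z]]$ such that the $H^0$-component $v_0$ of $v^\circ(0)$ is a unit.

With $\rho$ the stabilisation map to $\overline{\mathcal M}_{g,n}$, set
$$\Omega^Y[\chi,\tau]_{g,n}(a_1,\dots,a_n)=\sum_{\beta,m}\frac{Q^{\beta_X}\chi(\beta)}{m!}\,\rho_*\Big(\prod_{k\le n}\mathrm{ev}_k^*a_k\prod_{k>n}\mathrm{ev}_k^*\tau\cap[\overline{\mathcal M}_{g,n+m}(Y,\beta)]^{\rm vir}\Big),$$
$$\Omega^Y[\chi,\tau,v]_{g,n}=v_0^{-(2g-2+n)}\big(\mathsf T_{z(1-v/v_0)}\,\Omega^Y[\chi,\tau]\big)_{g,n}.$$

For $Y=X$ or $Z$, **each coefficient in $Q,t$ is a finite sum**. Indeed, only finitely many effective $\beta$ lie over a given $\beta_X$. The $H^0$-part of $\tau$ contributes nothing. Every other term of $\tau^\circ$ or $z(1-v^\circ/v_0)$ raises the cohomological degree on $\overline{\mathcal M}_{g,n}$.

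Let $*$ be the product defined by $\Omega^Y[\chi,\tau]_{0,3}$. For admissible $\partial$, the quantum connection is
$$\nabla_\partial=\partial-z^{-1}B_\partial,\qquad B_\partial=\big(\partial\tau+\partial\log(Q\chi)\big)*.$$
Here $\partial\log(Q\chi)$ is the class in $H^2(Y)\otimes R$ whose value on $\beta$ is $\partial\log(Q^{\beta_X}\chi(\beta))$. A map intertwining connections is called *flat*.

### 2.3 Statement

Put $s=2(r-1)$ and $R_\infty=\mathbb C[q^{\pm1/s}]$, with the derivation $q\partial_q$. Let $t$ be the general element of $H^{\rm ev}(\tilde X)$. Then $\Omega^{\tilde X}[q^{-D},t]$ is the ordinary Gromov–Witten CohFT of $\tilde X$. Give $z$ and $t$ degree $1$, give $q$ degree $r-1$, and give $Q^d$ degree $c_1(X)\cdot d$.

Let $u_0=0$, and let $u_1,\dots,u_{r-1}$ be the roots of $u^{r-1}=-q$. Put
$$(Y_0,\chi_0)=(X,1),\qquad (Y_i,\chi_i)=\big(Z,\ \beta\mapsto u_i^{-c_1(N)\cdot\beta}\big)\quad(1\le i\le r-1).$$

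**Theorem 1.** *Over $\Lambda=R_\infty[[Q,t]]$ there are classes $\tau_i$ on $Y_i$ and a unitary map*
$$\Psi=(\Psi_i):H(\tilde X)\otimes\Lambda[[z]]\longrightarrow\bigoplus_{i=0}^{r-1}H(Y_i)\otimes\Lambda[[z]]$$
*with the following properties.*

*(a) $\Psi$ is flat.*

*(b) $\tau_i$ has degree $1$, $\Psi_i$ has degree $(\dim Y_i-\dim X)/2$, and $\tau_i^\circ\in(r-1)u_i+H^{\ge4}(Y_i)\otimes R_\infty$.*

*(c) $\Psi_0^\circ$ is $H(X)$-linear. For $i\ge1$, $\Psi_i^\circ$ is $j^*$ followed by an $H(Z)$-linear map.*

*These genus-zero conditions determine each $\tau_i$, and each $\Psi_i$ up to sign. In all genera,*
$$\boxed{\ \Omega^{\tilde X}[q^{-D},t]=\Psi^\sharp\Big(\bigoplus_{i=0}^{r-1}\Omega^{Y_i}[\chi_i,\tau_i,\Psi_i1]\Big).\ }\tag{2}$$

The existence of a flat homogeneous unitary $\Psi$ is Iritani's theorem, which our proof does not use. The identity (2) is new.

## 3. Factors

A *theory* $(V,\eta,\Omega,\nabla,v)$ consists of a CohFT over $\Lambda$, a connection $\partial-B_\partial/z$ compatible with $\eta$, and a vector $v\in V[[z]]$. The data of §2.2 define a theory $\mathcal T^Y[\chi,\tau,v]$.

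A *factor of type* $Y\in\{X,Z\}$ of a theory consists of $(\chi,\tau)$ and a flat map $\Psi:V[[z]]\to H(Y)\otimes\Lambda[[z]]$ with $\Psi\Psi^\dagger=1$, such that
$$\Omega=(\Psi,\Psi')^\sharp\big(\Omega^Y[\chi,\tau,\Psi v]\oplus\Omega'\big)\tag{3}$$
for some unitary completion $(\Psi,\Psi')$ and some CohFT $\Omega'$. On $H(Y)$ the operator $B_\partial^\circ$ is a cup product, so it has a single eigenvalue. We call this the *$\partial$-eigenvalue* of the factor.

**Lemma 4.** *Let $R$ be a domain. A map intertwining $\partial-B(z)/z$ and $\partial-B'(z)/z$ vanishes if $B^\circ(0)$ and $B'^\circ(0)$ have no common eigenvalue.*

*Proof.* Its lowest coefficient in $z$ intertwines $B(0)$ and $B'(0)$, so is zero. ∎

**Lemma 5.**

1. *Being a factor is preserved by differential homomorphisms of coefficient rings, and can be checked after enlarging the ring.*
2. *A factor of a direct sum that vanishes on the second summand is a factor of the first.*
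3. *If $\Psi_i$ are factors with $\Psi_i\Psi_k^\dagger=0$ for $i\ne k$, and their ranks add up to that of $V$, then $\Omega=(\Psi_i)^\sharp\bigoplus\Omega^{Y_i}[\chi_i,\tau_i,\Psi_iv]$.*
4. *A factor of $\mathcal T^{\tilde X}[\chi,\tau,v]$ is also a factor of $\mathcal T^{\tilde X}[\chi,\tau,cv']$ whenever $c\in R^\times$ and $v'^\circ=v^\circ$.*

*Proof.* Two completions differ by a unitary map $1\oplus U$, and such a map preserves direct sums of CohFTs. So if (3) holds for one completion, it holds for all. This gives (2) and (3) of the lemma.

A completion exists over any ring over which $\Psi$ is defined. Put $\Pi=\Psi^\dagger\Psi$ and $\Pi_0=\Pi(0)$. Kato's operator
$$U=\big(\Pi_0\Pi+(1-\Pi_0)(1-\Pi)\big)\big(1-(\Pi-\Pi_0)^2\big)^{-1/2}$$
is unitary and satisfies $U\Pi=\Pi_0U$. Take $\Psi'=(1-\Pi_0)U$. By the finiteness in §2.2, condition (3) is now a family of polynomial identities between coefficients. This proves the first assertion.

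For the last assertion, translate (3) by $z(v-v')$ and use (1). Then multiply $\Omega_{g,n}$ by $c^{-(2g-2+n)}$. This commutes with $\sharp$, because $2g-2+n$ is additive over vertices. ∎

**Lemma 6.** *Let $\Psi$ be a flat map from a theory to the connection of $(Y,\chi,\tau)$, where $Y\in\{X,Z\}$ and $\Psi\Psi^\dagger=1$. Assume the source is $\mathcal T^{\tilde X}[\tilde\chi,\tilde\tau^\circ+t,\tilde v]$. Then $\Psi$ and $\tau$ are determined by $\Psi^\circ,\tau^\circ,\chi$. They are defined over any $\mathbb C$-subalgebra over which these three and the source are defined.*

*Proof.* Let $\omega$ be ample and integral on $X$. Grade monomials by their eigenvalue under $\mathsf d=\omega Q\partial_Q+\sum t^\alpha\partial_{t^\alpha}$. Flatness says
$$z\,\mathsf d\Psi=\big((\omega+\mathsf d\tau)*\big)\Psi-\Psi\big((\omega+t)*\big).$$
In weight $0$, this says that $\Psi^\circ$ commutes with $\omega\cup$. At $Q=0$ the product on $Y$ does not depend on $\tau$. So in weight $n>0$ the equation expresses
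$$(nz-\mathrm{ad}\,\omega)\big(\Psi_{(n)}-z^{-1}\tau_{(n)}\Psi^\circ\big)$$
through terms of lower weight. As $\mathrm{ad}\,\omega$ is nilpotent, we can solve for the second bracket. Its $z^{-1}$-coefficient gives $\tau_{(n)}$, because $\Psi^\circ\Psi^{\circ\dagger}=1$. We then obtain $\Psi_{(n)}$. ∎

## 4. Localisation on the cut

### 4.1 Geometry

Let $\mathbb T=\mathbb C^*$ act on $W=\mathrm{Bl}_{Z\times0}(X\times\mathbb P^1)$, with tangent weight $\lambda$ at $0\in\mathbb P^1$. Let $\hat\jmath:\hat D=\mathbb P(N\oplus\mathcal O)\to W$ be the exceptional divisor, with projection $\hat\pi$ to $Z$. Define equivariant classes $p=-[\hat D]$ and $h=[X\times\infty]$.

The fixed components $F$ are as follows. Here $\mathcal N_\pm$ is the part of the normal bundle of weight $\pm\lambda$, and $e_F$ is the product of the normal weights.

| $F$ | $\mathcal N_+$ | $\mathcal N_-$ | $p$ on $F$ | $h$ on $F$ | $e_F$ |
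|---|---|---|---|---|---|
| $\tilde X$ | $\mathcal O(-D)$ | $0$ | $-D$ | $0$ | $\lambda$ |
| $Z$ | $\mathcal O$ | $N$ | $-\lambda$ | $0$ | $\lambda(-\lambda)^r$ |
| $X$ | $0$ | $\mathcal O$ | $0$ | $-\lambda$ | $-\lambda$ |

Record a curve class $\beta$ by $Q^{\beta_X}y^{p\cdot\beta}x^{h\cdot\beta}$. Since $c_1(W)=c_1(X)+rp+2h$ nonequivariantly, we have $\deg y=r$ and $\deg x=2$. The effective classes with $\beta_X=0$ give the monomials in $y$ and $x/y$. The class $y$ is that of a line in a fibre of $\hat\pi$. Write $\partial_y=y\,\partial/\partial y$ and $\partial_x=x\,\partial/\partial x$.

Let $\mathcal T^W$ be the equivariant theory of $W$ at a general even class $\theta$. Its vector is $v=1$, and $B_y=p*$, $B_x=h*$. In this section $\theta$ plays the role of $t$.

**Lemma 7 (no poles).** *In a homogeneous $\mathbb C[\lambda]$-basis of $H_{\mathbb T}(W)$, the theory $\mathcal T^W$ is defined over $\mathbb C[\lambda,y^{\pm1}][[x]]$.*

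*Proof.* As $W$ is proper, all its Gromov–Witten classes are polynomial in $\lambda$. Fix $g$, the insertions, $\beta_X$ and $h\cdot\beta\ge0$. Then $p\cdot\beta$ is bounded below, since $p+2h$ is ample relative to $X$. It is bounded above, since the resulting class has nonnegative degree. ∎

### 4.2 The localisation formula

Let $\Omega^{\rm fix}_\sigma$ be the CohFT of $W^{\mathbb T}$ at $\sigma$, twisted by the inverse Euler class of the normal bundle. Identify its state space with $H_{\mathbb T}(W)\otimes\mathbb C(\lambda)$. Call a series *small* if it vanishes when $\theta$ and all Novikov variables of $W$ do.

Write $\langle\!\langle\cdots\rangle\!\rangle_\epsilon$ for genus-zero correlators with any number of further insertions $\epsilon(\psi)$. The fundamental solution $S_\sigma$, which is unitary, is defined by
$$\eta(a,S_\sigma b)=\eta(a,b)+\langle\!\langle a,b/(z-\psi)\rangle\!\rangle_\sigma .$$

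**Proposition 8.** *There are a small class $\sigma\equiv\theta$ and a unitary power series $L(z)\equiv1$, the congruences being modulo Novikov variables, such that*
$$L=S^{\rm fix}_\sigma\,(S^W_\theta)^{-1},\qquad \Omega^W_\theta=L^\sharp\,\mathsf T_{z(1-L1)}\,\Omega^{\rm fix}_\sigma .$$
*They are homogeneous of degrees $1$ and $0$. The coefficients of $S^W_\theta$ are rational in $z$ and are expanded at $z=0$.*

*Proof.* We first recall standard facts [G2; CG, Appendix 2], valid both for $W$ and for the twisted theory. For small $\epsilon(z)$ there is a unique small $\sigma$ such that $[S_\sigma(\epsilon-z)]_+$ is divisible by $z$. With $S=S_\sigma$ and dual bases $\phi_\alpha,\phi^\alpha$,
$$\epsilon-z+\sum\phi^\alpha\langle\!\langle\tfrac{\phi_\alpha}{-z-\psi}\rangle\!\rangle_\epsilon=S^{-1}[S(\epsilon-z)]_+,\tag4$$
$$f+\sum\phi^\alpha\langle\!\langle\tfrac{\phi_\alpha}{-z-\psi},f(\psi)\rangle\!\rangle_\epsilon=S^{-1}[Sf]_+,\tag5$$
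$$\sum\phi^\alpha\otimes\phi^\gamma\langle\!\langle\tfrac{\phi_\alpha}{-z-\psi},\tfrac{\phi_\gamma}{-w-\psi}\rangle\!\rangle_\epsilon=\frac{\eta^{-1}-(S^{-1}(z)\otimes S^{-1}(w))\eta^{-1}}{z+w}.\tag6$$

Next, push forward to $\overline{\mathcal M}_{g,n}$ the class with descendant insertions $f_1(\psi),\dots,f_n(\psi)$ and any number of $\epsilon(\psi)$. The result is
$$(\mathsf T_T\Omega_\sigma)_{g,n}\big([Sf_1]_+(\psi_1),\dots,[Sf_n]_+(\psi_n)\big),\qquad T=z+[S(\epsilon-z)]_+.\tag7$$
For $\epsilon=\sigma$ this is the comparison of descendants and ancestors [KM], which is an identity of cycles. In general, write $\epsilon=\sigma+(\epsilon-\sigma)$ and apply that case with the $(\epsilon-\sigma)$-markings retained. They acquire the insertion $[S(\epsilon-\sigma)]_+=T$. Now forget them. By $(*)$, the other $\psi$-classes may be replaced by their pullbacks. This gives (7).

We now apply virtual localisation [GP]. Call a component of a $\mathbb T$-fixed stable map *moving* if it does not map into $W^{\mathbb T}$. Such a component is a smooth rational curve with at most two special points. Call a connected component of the union of the other components a *vertex*.

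A node between a vertex and a moving component has nonzero smoothing weight, so it persists along the fixed locus. By the splitting property of the obstruction theory, the localisation contribution factors at such a node, with kernel $\eta^{-1}/(-\psi-\psi')$. A vertex contributes the twisted virtual class of $W^{\mathbb T}$. We cut at no other nodes, so we need no description of the moduli of moving components.

Consider the correlators in (4), (5) and (6) for $W$ at $\theta$, with $f=a$ constant. Keep only the fixed maps for which the markings carrying $z$ and $w$ lie on moving components. Call the three resulting series
$$\epsilon(z)-\theta,\qquad \mathsf l(z)a-a,\qquad \mathsf E(z,w).$$
At those markings $\psi$ has nonzero weight, so these are power series in $z$ and $w$. Let $\sigma$ and $S$ be attached to this $\epsilon$ in the twisted theory.

Now add the remaining fixed maps, cutting at the vertices that carry those markings. Using (4)–(6) for both theories gives
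$$-z(S^W)^{-1}1=S^{-1}[S(\epsilon-z)]_+,\qquad (S^W)^{-1}=S^{-1}[S\mathsf l]_+ .$$
Thus $L:=[S\mathsf l]_+$ equals $S(S^W)^{-1}$ and is unitary, and $T=z(1-L1)$.

In (6), the two markings either lie on the same vertex or are joined through a piece counted by $\mathsf E$. So the right side of (6) for $W$ exceeds that for the twisted theory by $(S^{-1}\otimes S^{-1})[(S\otimes S)\mathsf E]_{++}$. Equivalently,
$$[(S\otimes S)\mathsf E]_{++}=\frac{\eta^{-1}-(L(z)\otimes L(w))\eta^{-1}}{z+w}.$$

Finally, take a fixed map contributing to $\Omega^W_{g,n}$. Form the graph of its vertices and moving components, forget the $\theta$-markings, and stabilise. Only vertices survive. They form a stable graph $\Gamma$, and $\rho$ factors through $\mathrm{gl}_\Gamma$. The rest of the curve consists of genus-zero tails, legs and bridges. Together with the markings on the surviving vertices, these are counted by $\epsilon$, $\mathsf l$ and $\mathsf E$. Applying (7) at each vertex of $\Gamma$ gives the stated graph sum. ∎

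### 4.3 Normalisation

Let
$$\mathbb L=\mathbb C(\lambda^{1/s})((y^{1/s}))((x))(\ell_y,\ell_x),\qquad \ell_y=\log(y/\lambda^r),\quad \ell_x=\log(x/\lambda^2),$$
where the logarithms are adjoined as transcendentals. The specified derivations are $\partial_y$ and $\partial_x$. We also use the grading derivation $\mathfrak g=\lambda\,\partial/\partial\lambda+r\partial_y+2\partial_x$. Differential fields will carry all three, and "degree $k$" means $\mathfrak g$-eigenvalue $k$. The field of constants of $\mathbb L$ is $\mathbb C$.

On $\overline{\mathcal M}_{g,n}(F,\beta)$ the inverse Euler twist equals
$$e_F^{\,g-1}\,\lambda^{-c_1(\mathcal N_+)\cdot\beta}\,(-\lambda)^{-c_1(\mathcal N_-)\cdot\beta}\,\mathbf c_F .$$
Here $\mathbf c_F$ is a multiplicative class, polynomial in $\lambda^{-1}$, with constant term $1$. **Until we set $\lambda^{-1}=0$, the virtual classes and pairings in §§2.2–3 are twisted by $\mathbf c_F$, and coefficient rings contain $\lambda^{-1}$.** The arguments there are unchanged.

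Let $\sigma^\circ_{F,2}$ be the $H^2$-part of $\sigma_F^\circ$. Put
$$\Psi_F=e_F^{-1/2}L_F,\qquad \chi_F(\beta)=y^{p\cdot\beta}\lambda^{-c_1(\mathcal N_+)\cdot\beta}(-\lambda)^{-c_1(\mathcal N_-)\cdot\beta}e^{\sigma^\circ_{F,2}\cdot\beta},$$
where $L_F$ is the $F$-component of $L$. Put $\tau_F=\sigma_F-\sigma_{F,2}^\circ$, adding $-\lambda\ell_y$ when $F=Z$ and $-\lambda\ell_x$ when $F=X$. By the divisor and dilaton equations, Proposition 8 becomes
$$\Omega^W_\theta=(\Psi_F)^\sharp\bigoplus_F\Omega^F[\chi_F,\tau_F,\Psi_F1].\tag8$$
The quantum differential equations for $S^{\rm fix}$ and $S^W$ show that $(\Psi_F)$ is flat. The logarithms account for the weights of $p$ on $Z$ and of $h$ on $X$. Thus $\Psi_X$ and $\Psi_Z$ are homogeneous factors of $\mathcal T^W$ over $\mathbb L$.

Call an operator on $H_{\mathbb T}(W)$ *local* if it has the form $\hat\jmath_*G\hat\jmath^*$ with $G$ an $H(Z)$-linear operator on $H_{\mathbb T}(\hat D)$. Sums and products of local operators are local. Put
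$$h_\pm=\tfrac12\big(-\lambda\pm\lambda\sqrt{1+4x/\lambda^2}\big),\qquad m(u)=u^{r-1}(u+\lambda)+y.$$

**Lemma 9.**

1. *$L^\circ$ is $H(X)$-linear, and $\chi_X=1$.*
2. *The $\partial_y$- and $\partial_x$-eigenvalues of $\Psi_X$ are $0$ and $h_-$.*
3. *At $x=0$, $\sigma^\circ_{\tilde X}$ lies in the image of $j_*$, and $L^\circ-1$ is local.*
4. *At $x=0$, the $\partial_y$-eigenvalue of $\Psi_Z$ is the root $u_*=-\lambda+O(y)$ of $m$, and $\chi_Z(\beta)=u_*^{-c_1(N)\cdot\beta}$.*

*Proof.* (1) Curves with $\beta_X=0$ lie in fibres of $W\to X$, which gives linearity. Over $X\setminus Z$ their genus-zero moduli spaces are products of $X\setminus Z$ with those for $\mathbb P^1$. So $\epsilon_X^\circ$ restricts to a series with values in $H^0(X\setminus Z)$. The same holds for $\sigma_X^\circ$, since it is determined by the vanishing of the $z^0$-term of $e^{\sigma_X^\circ/z}(\epsilon_X^\circ-z)$. As $r\ge2$, the space $H^2(X)$ injects into $H^2(X\setminus Z)$. Hence $\sigma^\circ_{X,2}=0$.

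(2) Let $\mathrm{pt}\in H(X)$ be the point class. The classes $\mathrm{pt}$ and $h\cdot\mathrm{pt}$ are supported on a general fibre $\mathbb P^1$. On their span $B_y^\circ=0$, and $B_x^\circ$ satisfies the quantum relation $u^2+\lambda u=x$ of $\mathbb P^1$. So there is a joint eigenvector with eigenvalues $(0,h_-)$. On the summands for $\tilde X$ and $Z$ we have $B_x^\circ\equiv0$ modulo $x$, whereas $h_-\equiv-\lambda$. So $L^\circ(0)$ sends this eigenvector into the summand for $X$.

(3) At $Q=x=0$, all nonconstant curves lie in fibres of $\hat\pi$. Hence $(S^W)^\circ-1$ is local, and $\epsilon^\circ$ lies in the ideal $\mathrm{im}\,\hat\jmath_*$. The operator $S^\circ$ preserves this ideal, and $\sigma^\circ$ is the $z^0$-term of $S^\circ\epsilon^\circ$. So $\sigma^\circ$ lies in the ideal too, and $\sigma^\circ\cup$ is local. Therefore $S^\circ-1$ is local, and so is $L^\circ-1$.

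(4) At $x=0$ we have
$$B_y^\circ=p\cup{}+y\,\hat\jmath_*\hat\pi^*\hat\pi_*\hat\jmath^*.\tag9$$
Indeed, the coefficient of $y^k$ is $\hat\jmath_*G_k\hat\jmath^*$, where $G_k$ is $H(Z)[\lambda]$-linear of degree $-rk$. On the basis $1,p,\dots,p^r$, only $G_1(p^r)$ can be nonzero. It equals $1$, the number of lines through two points.

Put $c(u)=\sum c_k(N)u^{r-k}$, so that $c(p)(p+\lambda)=0$ on $\hat D$. By (9), $\hat\jmath^*(B_y^\circ)^k1$ equals $p^k$ for $k\le r$, and equals $p^{r+1}-yp$ for $k=r+1$.

By (3), $\Psi_Z^\circ(0)$ is $\hat\jmath^*$ followed by an $H(Z)$-linear map. It sends $1$ to a unit, and it intertwines $B_y^\circ$ with multiplication by $a=\partial_y(\tau_Z^\circ+\log\chi_Z)$. Hence
$$c(a)(a+\lambda)+ya=0,\qquad a|_{y=0}=-\lambda.$$
The $H^0$-part of this equation shows that the $H^0$-part of $a$ is $u_*$. After dividing by $a$, the $H^2$-part reads $m'(u_*)a_2=c_1(N)\,y/u_*$. That is, $a_2=-c_1(N)\,\partial_y\log u_*$. So $\chi_Z$ and $u_*^{-c_1(N)}$ have the same logarithmic derivative, and they agree at $y=0$. ∎

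## 5. Galois conjugation

Put $q=y/\lambda$ and $\xi=x\lambda^{r-1}/y$, so that $\deg\xi=1$. At fixed $\lambda$ we have $q\partial_q=\partial_y+\partial_x$ and $\xi\partial_\xi=\partial_x$.

Let $\mathcal O\subset\mathbb L$ be the span of the homogeneous elements of $R_\infty[[\lambda^{-1},\xi]]$, and let $\mathfrak n=(\lambda^{-1},\xi)$. Then $\mathcal O/\mathfrak n=R_\infty$. A homogeneous element outside $\mathfrak n$ is a unit, and has a square root in $\mathcal O$ if its degree is an integer.

The equation $m(u)=0$ reads $u^{r-1}(1+u/\lambda)=-q$. Its roots other than $u_*$ are therefore elements $U_1,\dots,U_{r-1}$ of $\mathcal O$, with $U_i\equiv u_i$ modulo $\mathfrak n$. Put $U_0=h_+$, which lies in $\mathfrak n$.

Set $\tilde v=L^\circ_{\tilde X}1$ and
$$\mathcal T_\lambda=\mathcal T^{\tilde X}[\chi_{\tilde X},\ \tau^\circ_{\tilde X}+t,\ \tilde v].$$

**Lemma 10.** *$\mathcal T_\lambda$ is defined over $\mathcal O$. Modulo $\mathfrak n$ it is the untwisted theory $\mathcal T^{\tilde X}[q^{-D},t,1]$.*

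*Proof.* By homogeneity, $\sigma^\circ_{\tilde X}$ and $\tilde v-1$ are sums of terms
$$\gamma\,z^lq^a\xi^b\lambda^{d-\deg\gamma-l-(r-1)a-b},\qquad a,b\ge0,\quad (a,b)\neq(0,0),$$
with $d=1$ and $d=0$ respectively. Such a term lies in $\mathfrak n$, except possibly when $d=1$, $b=0$ and $\deg\gamma=0$. Lemma 9(3) excludes that case.

It follows that $\chi_{\tilde X}\equiv q^{-D}$, and we know that $\mathbf c_{\tilde X}\equiv1$. Modulo any power of $\mathfrak n$, the dimension axiom leaves finitely many terms in each coefficient of the CohFT. ∎

**Proposition 11.** *For each $i=0,\dots,r-1$ there are a differential field $\mathbb K\supset\mathbb L$ and a factor $\Psi_i$ of type $Y_i$ over $\mathbb K$ as follows.*

- *It is a factor of $\mathcal T_\lambda$ if $i=0$, and of $\mathcal T_\lambda|_{x=0}$ if $i\ge1$.*
- *It has the degrees in Theorem 1(b) and satisfies Theorem 1(c).*
- *Its $q\partial_q$-eigenvalue is $U_i$.*
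- *Its character is $1$ if $i=0$, and $U_i^{-c_1(N)}$ if $i\ge1$.*

*Proof.* Let $\mathbb F\subset\mathbb F'\subset\mathbb L$ be differential fields with $\mathbb F'/\mathbb F$ Galois, and let $\gamma$ be in the Galois group. Then $\gamma$ commutes with the derivations. Form $\mathbb L\otimes_{\mathbb F',\gamma}\mathbb L$. Divide by a maximal differential ideal, which is prime in characteristic zero, and take fractions. This gives a differential field $\mathbb K\supset\mathbb L$ and a second differential embedding $\iota:\mathbb L\to\mathbb K$ that restricts to $\gamma$ on $\mathbb F'$. By Lemma 5(1), $\iota$ sends factors of a theory defined over $\mathbb F$ to factors of the *same* theory.

*The case $i=0$.* By Lemma 7, $\mathcal T^W$ is defined over $\mathbb F=\mathrm{Frac}\,\mathbb C[\lambda,y^{\pm1}][[x]]$. This field lies in $\mathrm{Frac}\,\mathbb C(y)[[\lambda,x]]$. There $\lambda^2+4x$ has order one at the maximal ideal, so it is not a square. Hence some $\gamma$ exchanges $h_-$ and $h_+$.

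The factor $\Phi=\iota\Psi_X$ has character $1$, and its $\partial_y$- and $\partial_x$-eigenvalues are $0$ and $h_+$. Its $\partial_x$-eigenvalue differs from that of $\Psi_X$. Its $\partial_y$-eigenvalue differs from that of $\Psi_Z$, by Lemma 9(4).

*The case $i\ge1$.* Set $x=0$ in all power series. Then $\mathcal T^W$ is defined over $\mathbb F=\mathbb C(\lambda,y)$. The polynomial $m$ is irreducible over $\mathbb F$, being monic and linear in $y$. So some $\gamma$ sends $u_*$ to $U_i$.

The factor $\Phi=\iota\Psi_Z$ has character $U_i^{-c_1(N)}$. Its $\partial_y$-eigenvalue is $U_i$, which differs from the eigenvalues $0$ and $u_*$ of $\Psi_X$ and $\Psi_Z$.

*Both cases.* Lemma 4 gives $\Phi\Psi_X^\dagger=0$ and $\Phi\Psi_Z^\dagger=0$. By (8), (1) and Lemma 5(2), the map
$$\Psi_i=\Phi\,\Psi_{\tilde X}^\dagger$$
is a factor of $\mathcal T^{\tilde X}[\chi_{\tilde X},\tau_{\tilde X},\Psi_{\tilde X}1]$. It is homogeneous because $\iota$ commutes with $\mathfrak g$. It satisfies (c) by Lemma 9(1) and (3), since $\hat\jmath^*$ restricts to $j^*$ on the summand $H(\tilde X)$.

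Since $\sigma\equiv\theta$, the formal implicit function theorem gives a homogeneous $\theta(Q,t)$ in the summand $H^{\rm ev}(\tilde X)$ with $\theta^\circ=0$ and $\tau_{\tilde X}=\tau^\circ_{\tilde X}+t$. Substituting it preserves flatness, by the chain rule. Finally, Lemma 5(4) lets us replace $\Psi_{\tilde X}1$ by $\tilde v$. ∎

## 6. The limit $\lambda\to\infty$: proof of Theorem 1

The factors of Proposition 11 live over an abstract field. We show that they are defined over a subring in which $\lambda^{-1}$ and $\xi$ can be set to zero. Fix $i$, write $(Y,\chi,\tau)$ for the data of $\Psi_i$, and put $x=0$ if $i\ge1$. Steps 1–3 take place at $Q=t=0$.

**Step 1: splitting the connection over $\mathcal O$.** At $x=0$, Lemma 9(3) shows that the operator $B_q^\circ$ of $\mathcal T_\lambda$ has the form $j_*Gj^*$, with $G$ an $H(Z)$-linear operator over $\mathcal O$. The computation (9), applied to $\tilde X$, lets us take $G\equiv-1+q\pi^*\pi_*$ modulo $\mathfrak n$.

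Put $B'=j^*j_*G$, acting on $H(D)\otimes\mathcal O$. Modulo $\mathfrak n$ and $H^{>0}(Z)$, the operator $B'$ has cyclic vector $1$ and characteristic polynomial $u^r+qu$. The map $j^*$ identifies the generalised eigenspaces of $B_q^\circ$ and $B'$ for nonzero eigenvalues. Since $\dim H(\tilde X)=\dim H(X)+(r-1)\dim H(Z)$, each $u_k$ is an eigenvalue of $B_q^\circ$ modulo $\mathfrak n$ with multiplicity $\dim H(Y_k)$.

The differences $u_k-u_l$ are units. Hensel's lemma and the usual order-by-order block diagonalisation in $z$ therefore give a graded decomposition
$$H(\tilde X)\otimes\mathcal O[[z]]=M_0\oplus\dots\oplus M_{r-1}$$
that is preserved by $z\nabla_q$ and lifts these generalised eigenspaces. By Lemma 4 the $M_k$ are mutually orthogonal. By the same lemma they are preserved by $H(X)$ and by $z\nabla_\xi$, both of which commute with $\nabla_q$.

Let $e$ be the component of $\tilde v$ in $M_i$. We claim that $M_i$ is a free $H(Y)\otimes\mathcal O[[z]]$-module with basis $e$.

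For $i=0$, reduce modulo $(\mathfrak n,z)$. The operator $B_q^\circ$ kills $\mathrm{pt}$, so $\mathrm{pt}\cdot e=\mathrm{pt}\ne0$. Every nonzero ideal of $H(X)$ contains $\mathrm{pt}$. Hence $\gamma\mapsto\gamma e$ is injective, and it is bijective by rank.

For $i\ge1$, split $q\partial_q-B'/z$ in the same way. Then $j^*$ identifies $M_i$ with the $u_i$-summand of $H(D)\otimes\mathcal O[[z]]$. That summand is an $H(Z)$-submodule, which defines the module structure. It is free of rank one on $j^*e$, because $1$ is cyclic and $u_i$ is a simple root.

**Step 2: the initial value of $\Psi_i$.** Since $U_i\equiv u_i$, Lemma 4 shows that $\Psi_i^\circ$ kills $M_k$ for $k\ne i$. So it is an isometry on $M_i$. By (c) it is given there by
$$\gamma e\longmapsto\gamma f,\qquad f=\Psi_i^\circ\tilde v.$$

Let $f_0$ be the $H^0$-part of $f(0)$. At $z=0$ we have $\eta(e,\mathrm{pt}\cdot e)=f_0^2$, and $\eta(\gamma e,\mathrm{pt}\cdot e)=0$ for $\gamma\in H^{>0}(Y)$. The pairing on $M_i$ is perfect over $\mathcal O$, so $f_0^2$ is a unit of $\mathcal O$. Its degree is an integer, so $f_0\in\mathcal O^\times$.

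For $\partial=q\partial_q$ or $\xi\partial_\xi$, write $\nabla_\partial e=-z^{-1}a_\partial e$ with $a_\partial\in H(Y)\otimes\mathcal O[[z]]$. Flatness of $\Psi_i^\circ$ says
$$a_\partial=\partial\big(w+\log\chi-z\log f_0\big),\qquad w:=\tau^\circ-z\log(f/f_0).\tag{10}$$
Both $\chi$ and $f_0$ take values in $\mathcal O^\times$. So $\partial w$ has coefficients in $\mathcal O$.

**Step 3: integration.** The series $w$ has degree $1$. Its $H^0z^0$-coefficient has degree $1$. Its $H^2z^0$- and $H^0z^1$-coefficients vanish. All other coefficients have negative integer degree.

Let $\mathbf k$ be the field of constants of $\mathbb K$. Integrate (10) monomial by monomial in $q$ and $\xi$. A coefficient of $w$ of degree $k$ then lies in
$$\mathcal O+\lambda^k(\mathbb C\ell_y+\mathbb C\ell_x+\mathbf k).$$
Logarithms arise only from monomials independent of $q$ and $\xi$, so they do not occur when $k=1$. The term in $\lambda\mathbf k$ of the $H^0$-part of $\tau^\circ$ affects neither the CohFT nor the connection, and we discard it.

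Thus $\tau^\circ$, $f$ and $\Psi_i^\circ$ are defined over the ring
$$R=\mathcal O+\lambda^{-1}\,\mathbf k[\ell_y,\ell_x]\cdot\mathcal O\ \subset\ \mathbb K .$$
By Lemma 6, so are $\tau$ and $\Psi_i$. By Lemma 5(1), $\Psi_i$ is a factor over $R$.

**Step 4: the limit.** The constants of a differential field extension are linearly disjoint from the base over the constants of the base [K, Ch. II, §1]. So $\mathcal O[\ell_y,\ell_x]\otimes_{\mathbb C}\mathbf k$ embeds in $\mathbb K$. Reduction modulo $\mathfrak n$ therefore defines a homomorphism $R\to R_\infty$. It commutes with $q\partial_q$ and $\mathfrak g$, and it removes the twists $\mathbf c_F$.

By Lemmas 5(1) and 10, the image of $\Psi_i$ is a factor of $\mathcal T^{\tilde X}[q^{-D},t,1]$. It has character $\chi_i$ and eigenvalue $u_i$, and it satisfies (a)–(c). The $u_i$ are distinct, so these $r$ factors are orthogonal by Lemma 4. Their ranks add up to $\dim H(\tilde X)$. Lemma 5(3) now gives (2).

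**Uniqueness.** Given any unitary $\Psi$ and classes $\tau_i$ satisfying (a)–(c), repeat Steps 1 and 2 over $R_\infty$. This determines $f_0^2$ and $q\partial_qw$. An element of $R_\infty$ of nonzero degree is determined by its derivative, so $w$ is determined. Hence so are $\tau_i^\circ$ and, up to sign, $\Psi_i^\circ$. Lemma 6 determines the rest. ∎

## 7. The Virasoro conjecture

Let $\mathcal D_Y$ be the total descendant potential of $Y$. Let $\mu$ act on $H^{a,b}(Y)$ by $a-\frac12\dim Y$. Put
$$\mathfrak l=z\partial_z+\tfrac12+\mu+c_1(Y)/z,\qquad \mathfrak l_k=z^{-1}(z\mathfrak l)^{k+1}\quad(k\ge-1).$$
The Virasoro operators $\mathsf L_k$ are the quantisations $\hat{\mathfrak l}_k$, with a constant added when $k=0$. They satisfy $[\mathsf L_k,\mathsf L_l]=(k-l)\mathsf L_{k+l}$. The statement $\mathrm{Vir}(Y)$ is that $\mathsf L_k\mathcal D_Y=0$ for all $k$ [Ge, G1].

Say that a potential $\mathcal A$ *satisfies* $\mathfrak l$ if each $\mathcal A^{-1}\hat{\mathfrak l}_k\mathcal A$ is independent of the insertion variables. Every $\mathsf L_k$ is a multiple of a commutator. So $\mathrm{Vir}(Y)$ holds if and only if $\mathcal D_Y$ satisfies $\mathfrak l$.

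The *ancestor potential* of a theory is
$$\exp\sum_{g,n}\frac{\hbar^{g-1}}{n!}\int\Omega_{g,n}(\mathbf t(\psi),\dots,\mathbf t(\psi)),$$
regarded as a function of $\mathbf q=\mathbf t-zv$. We use three standard facts [G1; CG, Appendix 2; CGT, §1.5].

- If $\Omega=\Psi^\sharp\Omega'$ and $v'=\Psi v$, then $\hat\Psi$ carries the ancestor potential of $\Omega$ to that of $\Omega'$, up to a constant factor.
- The ancestor potential of $Y$ at $\tau$ is $\hat S_\tau\mathcal D_Y$, up to a constant factor.
- Conjugation by $\hat\Psi$ or $\hat S_\tau$ commutes with quantisation, up to an additive constant.

Homogeneity of $S_\tau$ gives
$$S_\tau\mathfrak lS_\tau^{-1}=\mathfrak l^\tau:=z\partial_z+\tfrac12+\mu+(\mathcal E*)/z,$$
where $\mathcal E$ is the Euler vector field.

*Proof of Theorem 2.* Set $t=0$ in Theorem 1, and let $\mathcal A_i$ be the ancestor potential of $\mathcal T^{Y_i}[\chi_i,\tau_i,\Psi_i1]$.

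**The summands.** We claim that $\mathcal A_i$ satisfies $\mathfrak l^{\tau_i}$ if and only if $\mathcal D_{Y_i}$ satisfies $\mathfrak l$ after the substitution $Q^\beta\mapsto Q^{\beta_X}\chi_i(\beta)$.

Scaling $v$ by $c$ is the substitution $(\mathbf q,\hbar)\mapsto(\mathbf q/c,\hbar/c^2)$, which preserves quantised quadratic operators. The $H^0$-part of $\tau_i$ adds a scalar to $z\mathfrak l^{\tau_i}$, which changes the operators $\mathfrak l_k^{\tau_i}$ by a triangular substitution. So we may assume $v_0=1$ and $\tau_i^\circ\in H^{\ge4}$. The remaining shifts, by $\tau_i$ and by $z(1-v)$, only re-expand the same function of $\mathbf q$ about another point. These re-expansions and their inverses are finite sums, as in §2.2. The claim now follows from the second and third facts.

**The map $\Psi$.** Let the circle act on $H^{a,b}$ with weight $a-b$. This action preserves Gromov–Witten invariants, and hence conditions (a)–(c). By uniqueness, $\Psi$ preserves $a-b$, and $\tau_i$ is a sum of classes of types $(k,k)$. So (b) gives
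$$(z\partial_z+\mathrm{Eul})\Psi_i+\mu\Psi_i-\Psi_i\mu=0,\qquad \mathrm{Eul}=(r-1)q\partial_q+c_1(X)Q\partial_Q .$$
Flatness gives $z\,\mathrm{Eul}\,\Psi_i=(\mathcal E*)\Psi_i-\Psi_i(\mathcal E*)$. Together these show that $\Psi$ conjugates the operator $\mathfrak l^0$ of $\tilde X$ to $\bigoplus\mathfrak l^{\tau_i}$.

By (2), $\mathrm{Vir}(\tilde X)$ therefore holds if and only if $\prod\mathcal A_i$ satisfies $\bigoplus\mathfrak l^{\tau_i}$. The $\mathcal A_i$ have disjoint variables, so this holds if and only if each $\mathcal A_i$ satisfies $\mathfrak l^{\tau_i}$. This proves the theorem, except that we must still separate curve classes of $Z$ with the same image in $X$.

**Separating curve classes.** Write $\mathcal D_Z^{-1}\mathsf L_k\mathcal D_Z=\sum Q^\beta G_\beta$. For $\gamma\in H^{1,1}(Z)$, the operator $\gamma/z$ commutes with $\mathfrak l_k$. The divisor equation then gives $V_\gamma G_\beta=(\gamma\cdot\beta)G_\beta$ for $\beta\ne0$, where $V_\gamma$ is the vector field in the insertion variables that appears in that equation.

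Suppose the finite sum $\sum_{\beta_X=d}\chi_i(\beta)G_\beta$ is constant, with $d\ne0$. Decompose it into joint eigenvectors of the $V_\gamma$. The sum of the $G_\beta$ over each class modulo torsion must then vanish. For $d=0$ the only class is $\beta=0$. So $\mathcal D_Z$, with curve classes taken modulo torsion, satisfies $\mathfrak l$. ∎

*Proof of Corollary 3.* By weak factorisation [AKMW], birational smooth projective varieties are joined by blow-ups and blow-downs of smooth projective varieties along smooth centres. In dimension at most three the nontrivial centres are points and curves. These satisfy Vir [Ko, OP], and so does $\mathbb P^3$ [G1]. This proves the first statement. For the second, embed a given variety in a projective space with codimension at least two and apply the converse in Theorem 2. ∎

## 8. Projective bundles

**Theorem 12.** *Let $N$ be any vector bundle of rank $r\ge2$ on a smooth connected projective variety $Z$. Give a curve class $\beta$ of $\mathbb P(N)$ the weight $Q^{\pi_*\beta}q^{c_1(\mathcal O(1))\cdot\beta}$. Let $u_1,\dots,u_r$ be the roots of $u^r=q$. Then over $\mathbb C[q^{\pm1/2r}][[Q,t]]$ there are classes $\tau_i$ and a flat homogeneous unitary map $\Psi$ with*
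$$\Omega^{\mathbb P(N)}_t=\Psi^\sharp\bigoplus_{i=1}^r\Omega^Z[u_i^{-c_1(N)},\tau_i,\Psi_i1].$$
*Moreover, $\mathrm{Vir}(\mathbb P(N))$ holds if and only if $\mathrm{Vir}(Z)$ does.*

*Proof.* Run the case $i\ge1$ of the argument on the cut $W=\hat D=\mathbb P(N\oplus\mathcal O)$. Its fixed components are $Z$ and $\mathbb P(N)$. The latter plays the roles of both $\tilde X$ and $D$, and $Q$ now records curve classes in $Z$. The changes are as follows.

- There is no variable $x$. We take $s=2r$, $\deg y=r+1$, $\deg q=r$, $\deg Q^d=(c_1(Z)+c_1(N))\cdot d$ and $\ell_y=\log(y/\lambda^{r+1})$.
- The normal bundles are $\mathcal N_+=\mathcal O(1)$ on $\mathbb P(N)$ and $\mathcal N_-=N$ on $Z$.
- "Local" means $H(Z)$-linear, which is automatic at $Q=0$.
- Formula (9) becomes $B_y^\circ=p\cup{}+y\hat\pi^*\hat\pi_*$. Hence $c(a)(a+\lambda)=y$ and $m(u)=u^r(u+\lambda)-y$. Again $\chi_Z=u_*^{-c_1(N)}$.
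- The polynomial $m$ is irreducible, and its other roots satisfy $u^r(1+u/\lambda)=q$.
- In Lemma 10 the exponent of $\lambda$ is at most $1-r<0$, so there is no exceptional term.
- In Step 1 of §6, take $B'=B_q^\circ$, with reduced characteristic polynomial $u^r-q$. The $H^0$-part of $\tau_i^\circ$ becomes $ru_i$.

With these changes §§4–7 apply as written. The substitution of Novikov variables is now injective, so no curve classes need to be separated. ∎
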